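\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diam}{diam}

\title{Smooth structures through Sobolev algebras}
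\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cL$ be the generator of a symmetric Feller diffusion on a locally compact space $M$, and let $L^p_\alpha$ be the associated Sobolev spaces. Suppose that, for one $p\in(1,+\infty)$, these spaces are algebras for arbitrarily large $\alpha$, or merely that their intersection is an algebra. We prove that a dense open subset of $M$ is then a smooth manifold, on which the measure is smooth and $\cL$ is a second order differential operator satisfying H\"ormander's condition. No metric, volume estimate or heat kernel estimate is assumed. The exceptional set is identified exactly, and it can have positive measure. As consequences, we characterise H\"ormander operators on closed manifolds among all symmetric diffusions, and we show that on a space with no Euclidean open subset no such diffusion has Sobolev algebras of large order.
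\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strichartz proved in \cite{St} that the Bessel potential space $L^p_\alpha(\R^n)$ is stable under pointwise multiplication as soon as $1<p<+\infty$ and $\alpha p>n$. Kato and Ponce \cite{KP} showed that the same is true of $L^p_\alpha(\R^n)\cap L^\infty(\R^n)$ for every $\alpha>0$. Both statements make sense when the Laplacian is replaced by the generator of any symmetric Markov semigroup. Because of their role in nonlinear PDEs, much work has gone into finding the spaces on which they remain true.

The positive results are of two kinds. Those of the first kind hold at all orders $\alpha$, and they start from a differential calculus. They cover stratified groups \cite{Bo}, unimodular Lie groups \cite{CRT}, general connected Lie groups \cite{BPTV}, and sums of squares of vector fields with suitable heat kernel bounds \cite{Br}. Those of the second kind use only the heat semigroup, and they concern small orders. After the work of Badr, Bernicot and Russ \cite{BBR}, Bernicot, Coulhon and Frey \cite{BCF} obtained the algebra property for $0<\alpha<1$ and $1<p\le 2$ on every doubling Dirichlet space with a ``carr\'e du champ'' and a Gaussian upper bound. They also treated $p>2$ under gradient estimates; see \cite{BF} for a wider range.

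In the other direction, Ben-Bassat, Strichartz and Teplyaev \cite{BST} found that the domain of the Laplacian on the Sierpi\'nski gasket is not an algebra. Coulhon and Rogers \cite{CR} gave fractal counterexamples for a large set of pairs $(\alpha,p)$. These results rest on the behaviour of harmonic functions at junction points of particular self-similar sets.

This leaves a basic question. On which spaces does Strichartz's theorem hold at all large orders? Is the differential calculus only a convenient tool, or is it necessary?

We show that it is necessary. \emph{If the functions which belong to all the Sobolev spaces of a symmetric diffusion form an algebra, then, outside a closed nowhere dense set, the space is a smooth manifold and the generator is a H\"ormander operator.} The dimension, the charts, the smoothness of the measure and the bracket condition all come out of this one hypothesis. The result is thus a converse both to Strichartz's theorem and to H\"ormander's regularity theorem \cite{Ho}.

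The closest earlier result that we know is Connes' reconstruction theorem \cite{Co}, which recovers a closed manifold from a commutative spectral triple. We borrow its general plan: integrate derivations, study the joint distribution of candidate coordinates, and prove that these coordinates are locally injective. The hypotheses and the arguments are different. The axioms of \cite{Co} prescribe the dimension, supply the coordinates through an orientation cycle, and include a regularity condition of elliptic type. None of these is available here, and the operators that we obtain need not be elliptic.

\subsection{The setting}

Let $M$ be a locally compact separable metrisable space and $\mu$ a Radon measure with full support. All functions are real-valued. Let $(\cE,\cF)$ be a strongly local regular Dirichlet form on $L^2(M,\mu)$, with generator $\cL\ge0$ and semigroup $P_t=e^{-t\cL}$. We write $\cE(f,g)=\int_M d\Gamma(f,g)$, and we use the Leibniz rule, the chain rule and the Cauchy--Schwarz inequality for the energy measure $d\Gamma$; see \cite[Section 3.2]{FOT}. The semigroup is contractive on every $L^p$, and analytic if $1<p<+\infty$ \cite{Ste}.

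We call $(M,\mu,\cE)$ a \emph{diffusion space} if, in addition, the semigroup is Feller: for $f\in C_c(M)$, one has $P_tf\in C_0(M)$ and $\|P_tf-f\|_\infty\to0$ as $t\to0$. This condition only ties the topology of $M$ to the operator; see Remark \ref{rem:feller}.

For $1<p<+\infty$ and $\alpha\ge0$, set
$$L^p_\alpha:=(I+\cL)^{-\alpha/2}L^p(M,\mu),\qquad L^p_\infty:=\bigcap_{\alpha>0}L^p_\alpha .$$
We abbreviate $H^\alpha:=L^2_\alpha$ and $H^\infty:=L^2_\infty$. The space $L^p_\infty$ is a Fr\'echet space for the norms $\|(I+\cL)^{k}f\|_p$.

\begin{definition}
Property $A(\alpha,p)$ holds if $L^p_\alpha\cap L^\infty$ is stable under pointwise products. Property $A(\infty,p)$ holds if $L^p_\infty$ is stable under pointwise products.
\end{definition}

Our $A(\alpha,p)$ is a weak, inhomogeneous form of the property with the same name in \cite{BCF}: no Leibniz inequality is required. If $L^p_\alpha$ is an algebra for arbitrarily large $\alpha$, as in Strichartz's theorem, then $A(\infty,p)$ holds.

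We shall also meet the estimate
\begin{equation}\label{U}\tag{$U_\nu$}
\|P_t\|_{1\to\infty}\lesssim t^{-\nu/2},\qquad 0<t\le1 .
\end{equation}
It implies $L^p_\infty\subset L^\infty$. Hence, under \eqref{U}, property $A(\infty,p)$ follows from $A(\alpha,p)$ for arbitrarily large $\alpha$.

\subsection{H\"ormander operators and rank}

\begin{definition}\label{def:H}
We say that $\cL$ is a \emph{H\"ormander operator} on an open set $O\subset M$ if $O$, with its topology, has a structure of $C^\infty$ manifold without boundary such that:
\begin{itemize}
\item $C_c^\infty(O)$ is contained in the domain of $\cL$, and in local coordinates
\begin{equation}\label{eq:H}
d\mu=\rho\,dz,\qquad \cL u=-\frac1\rho\sum_{i,j}\partial_i(\rho\, a_{ij}\,\partial_ju),
\end{equation}
where $\rho>0$ and the symmetric matrix $(a_{ij})\ge0$ are smooth;
\item the vector fields $\sum_ja_{ij}\partial_j$ and their iterated brackets span the tangent space at every point.
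\end{itemize}
Different components of $O$ may have different dimensions, and dimension $0$ is allowed.
\end{definition}

The rank of $(a_{ij})$ is locally constant on a dense open subset of $O$. There the definition says that $\cL$ is locally a sub-Laplacian $\sum_iY_i^*Y_i$, with smooth bracket generating vector fields $Y_i$.

We recall the subelliptic regularity theorem, due to H\"ormander \cite{Ho} for sums of squares and to Ole\u{\i}nik and Radkevi\v{c} \cite[Chapter II]{OR} in general. Near each point of $O$ there is $\eps>0$ such that $u,\cL u\in W^{s,2}_{\rm loc}$ implies $u\in W^{s+\eps,2}_{\rm loc}$, for all $s\ge 0$. In particular,
\begin{equation}\label{eq:hypo}
\text{every element of $H^\infty$ is smooth on $O$.}
\end{equation}
This will be used only for the converse parts of our statements.

Now let $(M,\mu,\cE)$ be any diffusion space satisfying $A(\infty,p)$. Let $\cC$ be the set of compactly supported elements of $L^p_\infty$. We shall see that $\cC$ is an algebra of continuous functions which is stable under $\cL$. For $f,u\in\cC$, define
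\begin{equation}\label{eq:grad}
X_fu:=\Upsilon(f,u):=\tfrac12\big(f\,\cL u+u\,\cL f-\cL(fu)\big).
\end{equation}
One should think of $X_f$ as the gradient of $f$.

\begin{definition}
Let $\fg$ be the Lie algebra of operators on $\cC$ generated by the operators $hX_f$, with $h,f\in\cC$. For $x\in M$, let $T_x$ be the space of linear forms $u\mapsto Zu(x)$, with $Z\in\fg$. The \emph{rank} at $x$ is $\rk(x):=\dim T_x$. The \emph{regular set} $\Omega$ is the set of points near which $\rk$ is constant.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $(M,\mu,\cE)$ be a diffusion space satisfying $A(\infty,p)$ for some $p\in(1,+\infty)$. Then
\begin{itemize}
\item[(a)] \eqref{U} holds for some $\nu>0$, and for every such $\nu$ one has $\rk\le\nu$ on $M$. The regular set $\Omega$ is open and dense.
\item[(b)] $\cL$ is a H\"ormander operator on $\Omega$. The dimension of $\Omega$ at $x$ is $\rk(x)$, and $C_c^\infty(\Omega)$ is the set of elements of $L^p_\infty$ with compact support in $\Omega$.
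\item[(c)] $\Omega$ contains every open set on which $\cL$ is a H\"ormander operator.
\end{itemize}
\end{theorem}

Statement (a) is proven in Propositions \ref{prop:dim} and \ref{prop:rank}. Statements (b) and (c) are proven in Section \ref{sec:charts}. In the compact case we obtain a characterisation.

\begin{theorem}\label{thm:compact}
Let $(M,\mu,\cE)$ be a compact diffusion space and $p\in(1,+\infty)$. The following are equivalent:
\begin{itemize}
\item[(i)] $M$ is a closed smooth manifold and $\cL$ is a H\"ormander operator on $M$;
\item[(ii)] $A(\infty,p)$ holds and the rank is locally constant.
\end{itemize}
The condition on the rank can be dropped if the group of homeomorphisms preserving $\mu$ and $\cE$ has only dense orbits.
\end{theorem}

For the Sobolev algebra problem, the consequence is the following.

\begin{coro}\label{cor:fail}
Let $(M,\mu,\cE)$ be a diffusion space such that $\cL$ is not a H\"ormander operator on any dense open set. For every $p\in(1,+\infty)$ there are $f\in L^p_\infty$ and $\alpha_0$ such that $f^2\notin L^p_{\alpha_0}$. Hence $L^p_\alpha$ is not an algebra for any $\alpha\ge\alpha_0$. If \eqref{U} holds, then $A(\alpha,p)$ fails for every $\alpha\ge\alpha_0$.
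\end{coro}

These two statements are proven in Section \ref{sec:cons}.

\begin{example}
Sierpi\'nski gaskets and carpets, Vicsek sets and Laakso spaces \cite{La} have no open subset homeomorphic to a Euclidean space. Corollary \ref{cor:fail} therefore applies to \emph{every} measure and \emph{every} symmetric Feller diffusion on them. Neither the measure nor the diffusion has to be self-similar.
\end{example}

\begin{example}
Consider a doubling Dirichlet space as in \cite{BCF}, with the scale-invariant $L^2$ Poincar\'e inequality and $\inf_x\mu(B(x,1))>0$. Its heat kernel is continuous and satisfies Gaussian bounds \cite{Stu}, so it is a diffusion space satisfying \eqref{U}. By \cite{BCF}, the algebra property holds for all $p$ and all small $\alpha$. Theorem \ref{thm:main} shows that it can persist at all orders only if a dense open subset is a sub-Riemannian manifold. For instance, it fails at large orders on the gasket with the Kusuoka measure, which has a carr\'e du champ and Gaussian heat kernel bounds \cite{Ki}.
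\end{example}

\begin{example}
Let $\cL=-\dv(A\nabla)$ on $\R^N$, with $A$ real, symmetric, bounded, measurable and uniformly elliptic. If $A(\alpha,p)$ holds for arbitrarily large $\alpha$, then, outside a closed null set, $\cL$ becomes a smooth elliptic operator in suitable local coordinates (Proposition \ref{prop:ell}). A change of coordinates is needed, as one sees by pulling back the Laplacian by a volume preserving bi-Lipschitz map.
\end{example}

\begin{example}
The singular set $M\setminus\Omega$ cannot be avoided. Let $\T=\R/2\pi\mathbb Z$. The flat orbifold $\T^3/\{\pm1\}$ inherits $A(\alpha,p)$ from $\T^3$ for all $\alpha$ and $p$, but it is not a topological manifold. In Appendix \ref{app} we show that every closed nowhere dense subset of the circle occurs as a singular set, with its Lebesgue measure. So ``dense'' cannot be replaced by ``of full measure'' in Theorem \ref{thm:main}.
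\end{example}

Let us describe the proof. Integration by parts bounds the rank by $\nu$. Near a regular point, one then finds functions $\Phi_1,\dots,\Phi_n$ and commuting derivations $D_1,\dots,D_n$ with $D_i\Phi_j=\delta_{ij}$. The difficulty is to show that $\Phi$ is injective. Commuting derivations need not generate commuting flows, as Nelson's example \cite{Ne} shows, and a priori $\Phi$ could branch on a dense set.

We integrate the fields $hX_f$ by adding the degenerate viscosity $\eps\cL$. The estimates are made in the Sobolev norms defined by the $D_i$, rather than those defined by $\cL$, and in these norms they are uniform in $\eps$. We then show that the integrable fields form a Lie algebra, so that the radial field $\sum_i(\Phi_i-z_i)D_i$, suitably cut off, has a flow. This flow flattens any function without changing its values on the fibre $\Phi^{-1}(z)$. A compactness argument shows that the fibre is locally a single point.

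The argument is qualitative. It gives no bound for $\alpha_0$ in Corollary \ref{cor:fail}, and we do not classify the possible singularities.

\section{Preliminaries and test functions}

From now on, and until the end of Section \ref{sec:charts}, $(M,\mu,\cE)$ is a diffusion space satisfying $A(\infty,p)$.

\subsection{Finite dimension}

The first step combines the closed graph theorem with a classical extrapolation argument (see \cite[Chapter II]{VSC}).

\begin{proposition}\label{prop:dim}
The product is continuous on $L^p_\infty$, and \eqref{U} holds for some $\nu>0$. Moreover, $L^q_\alpha$ embeds continuously into $C_0(M)$ whenever $1<q<+\infty$ and $\alpha q>\nu$.
\end{proposition}

\begin{proof}
Multiplication by a fixed element of $L^p_\infty$ has a closed graph, because $L^p$ convergence gives almost everywhere convergence along a subsequence. The product is thus separately continuous, and it is jointly continuous by the Banach--Steinhaus theorem. So, for some integer $k$,
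$$\|f\|_{2p}^2=\|f^2\|_p\lesssim\|(I+\cL)^kf\|_p^2,\qquad f\in L^p_\infty .$$
By analyticity, $\|P_t\|_{p\to2p}\lesssim t^{-k}$ for $t\le1$.

Suppose in general that $\|P_t\|_{a\to\kappa a}\le Ct^{-k}$ for $t\le 1$, where $a\ge1$ and $\kappa>1$. Interpolation with the contractivity on $L^\infty$ gives
$$\|P_t\|_{\kappa^ja\to\kappa^{j+1}a}\le(Ct^{-k})^{\kappa^{-j}},\qquad j\ge0 .$$
Composing these bounds at the times $2^{-j-1}t$, we get $\|P_t\|_{a\to\infty}\lesssim t^{-k\kappa/(\kappa-1)}$. We apply this first with $a=p$. By duality, $\|P_t\|_{1\to p'}$ is bounded by a power of $t^{-1}$. A second application, with $a=1$, gives \eqref{U}.

It follows that $\|P_t\|_{q\to\infty}\lesssim 1+t^{-\nu/(2q)}$, and $P_tL^q\subset C_0(M)$ by the Feller property and density. The last claim follows from the formula $(I+\cL)^{-\alpha/2}=c_\alpha\int_0^{+\infty}t^{\alpha/2-1}e^{-t}P_t\,dt$.
\end{proof}

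We always use continuous representatives. The next lemma allows us to work in $L^2$.

\begin{lemma}\label{lem:mult}
Multiplication by any $f\in L^p_\infty$ is continuous on $H^\infty$.
\end{lemma}

\begin{proof}
Given $k\ge1$, there is $m\ge1$ such that $\|\cL^k(fu)\|_p\lesssim\|(I+\cL)^mu\|_p$ on $L^p_\infty$. For $s,t\in(0,1]$, the operator $(I-P_s)^kfP_t$ therefore has norm $O(s^kt^{-m})$ on $L^p$. Its norm on $L^{p'}$ is at most $2^k\|f\|_\infty$. By interpolation, its norm on $L^2$ is $O(s^{k/2}t^{-m/2})$. Taking $s=2^{-j}$, $j\geq 0$, and using the spectral theorem, we obtain
$$\|fP_tu\|_{H^{k-1}}\lesssim(1+t^{-m/2})\|u\|_2,\qquad t>0 .$$
Integration against $t^{m-1}e^{-t}dt$ shows that $f$ multiplies $H^{2m}$ boundedly into $H^{k-1}$.
\end{proof}

Thus $\cB:=L^p_\infty\cap H^\infty$ is a subalgebra of $\cF\cap C_0(M)$ which is stable under $\cL$. For $f,g\in\cB$ and $h\in\cF\cap C_c(M)$, the definition of the energy measure reads
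$$2\int h\,d\Gamma(f,g)=\cE(f,gh)+\cE(g,fh)-\cE(fg,h).$$
Hence $d\Gamma(f,g)=\Upsilon(f,g)\,d\mu$, where $\Upsilon(f,g)\in\cB$ is given by \eqref{eq:grad}.

\begin{rem}\label{rem:feller}
So far the Feller property has been used only to get continuous representatives. Without it, $\cB$ is still an algebra of bounded functions, on which $P_t$ is strongly continuous for the uniform norm. One can then pass to the regular representation of $\cE$ on the spectrum of the uniform closure of $\cB$ (see \cite[Appendix A.4]{FOT}), where the semigroup is Feller.
\end{rem}

\subsection{Test functions}

For a compact set $K$, let $\cC_K$ be the set of elements of $\cC$ supported in $K$. For an open set $U$, let $\cC(U)$ be the union of the spaces $\cC_K$ with $K\subset U$.

\begin{proposition}\label{prop:test}
\begin{itemize}
\item[(i)] For every $q\in(1,+\infty)$, $\cC$ is the set of compactly supported elements of $L^q_\infty$. Moreover $\cL\,\cC_K\subset\cC_K$.
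\item[(ii)] $\cC\cdot H^\infty\subset\cC$.
\item[(iii)] If $u_1,\dots,u_m\in\cC$ and $F\in C^\infty(\R^m)$ satisfies $F(0)=0$, then $F(u_1,\dots,u_m)\in\cC$.
\item[(iv)] If $K$ is a compact subset of an open set $U$, there is $\chi\in\cC(U)$ with $0\le\chi\le1$ and $\chi=1$ near $K$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f\in L^q_\infty$ be supported in $K$. Then $f\in L^1\cap L^\infty$, and $t^{-1}\langle f-P_tf,g\rangle$ tends to $\langle\cL f,g\rangle$ for every $g\in L^{q'}$. Taking $g=f$ shows that $f\in\cF$. Taking $g\in\cF\cap C_c(M\setminus K)$ shows, by locality, that $\cL f$ is supported in $K$. By induction, all the functions $\cL^kf$ are bounded and supported in $K$. The identity $v-P_tv=\int_0^tP_s\cL v\,ds$, with $v=\cL^kf$, now shows that $f\in L^r_\infty$ for every $r\in(1,+\infty)$. This proves (i), and (ii) follows from Lemma \ref{lem:mult}.

Let $u=(u_1,\dots,u_m)\in\cB^m$, and let $F$ be as in (iii). By the chain rule, $F(u)$ lies in the $L^2$ domain of $\cL$, and
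$$\cL F(u)=\sum_i\partial_iF(u)\,\cL u_i-\sum_{i,j}\partial_i\partial_jF(u)\,\Upsilon(u_i,u_j).$$
The right-hand side is again a smooth function, vanishing at the origin, of finitely many elements of $\cB$. By induction $F(u)\in H^\infty$, which gives (iii).

For (iv), take $g\in C_c(U)$ equal to $1$ on $K$, and $t>0$ such that $\|P_tg-g\|_\infty<1/4$. Then $P_tg\in\cB$. Set $\chi=F(P_tg)$, where $F$ is smooth and non-decreasing, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,+\infty)$.
\end{proof}

We endow $\cC_K$ with the topology of $H^\infty$. It is then a Fr\'echet algebra.

\subsection{Compactness and off-diagonal estimates}

\begin{lemma}\label{lem:compact}
Let $K$ be compact and $s>\nu/2$. Every subset of $\cC_K$ which is bounded in $H^{s+1}$ is equicontinuous.
\end{lemma}

\begin{proof}
The operator $\mathbf 1_KP_t$ maps $L^2$ into $L^\infty(K)$, so it is a Hilbert--Schmidt operator on $L^2$. For $u\in\cC_K$ we have $\|u-\mathbf 1_KP_tu\|_2\le\sqrt t\,\|u\|_{H^1}$. The set in question is therefore relatively compact in $L^2$. By interpolation it is relatively compact in $H^s$, hence in $C_0(M)$.
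\end{proof}

\begin{lemma}\label{lem:off}
Let $K$ be compact, and let $\chi\in\cC$ be equal to $1$ near $K$. For every $k$, every $t\in(0,1]$ and every $v\in\cC_K$,
$$\big\|[\cL,\chi]P_tv\big\|_{H^k}\le C_k\|v\|_2 .$$
\end{lemma}

\begin{proof}
Choose $\psi\in\cC(M\setminus K)$ equal to $1$ near the compact set $\supp\chi\setminus\operatorname{int}\{\chi=1\}$. By locality, $[\cL,\chi]w=[\cL,\chi](\psi w)$ for $w\in H^\infty$. Since $[\cL,\chi]$ is continuous on $H^\infty$, it suffices to estimate $\|\psi P_tv\|_{H^k}$ for all $k$.

We use the Davies--Gaffney argument. Take $\phi\in\cC$ equal to $1$ on $K$ and to $0$ on $\supp\psi$. For $\lambda>0$, the Leibniz rule and the Cauchy--Schwarz inequality give
$$\frac d{dt}\|e^{-\lambda\phi}P_tv\|_2^2\le2\lambda^2\|\Upsilon(\phi,\phi)\|_\infty\|e^{-\lambda\phi}P_tv\|_2^2 .$$
Optimising in $\lambda$, we get $\|\psi P_tv\|_2\lesssim e^{-c/t}\|v\|_2$ with $c>0$. On the other hand, Lemma \ref{lem:mult} gives $\|\psi P_tv\|_{H^{2k}}\lesssim t^{-m}\|v\|_2$ for some $m$. We conclude with the inequality $\|w\|_{H^k}^2\le\|w\|_2\|w\|_{H^{2k}}$.
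\end{proof}

\section{Vector fields}

\subsection{The Lie algebra $\fg$}

For an open set $U$, let $\fg(U)$ be the Lie algebra generated by the operators $hX_f$ with $h\in\cC(U)$ and $f\in\cC$.

\begin{lemma}\label{lem:g}
Every $Z\in\fg$ has the following properties.
\begin{itemize}
\item[(i)] $Z$ is continuous for the topology of $H^\infty$, and $Zu=0$ on any open set where $u$ is constant.
\item[(ii)] $Z$ satisfies the chain rule for the compositions of Proposition \ref{prop:test} {\rm(iii)}. In particular, it satisfies the Leibniz rule.
\item[(iii)] There is a function $\dv Z\in\cC$ such that $\int Zu\,d\mu=-\int u\dv Z\,d\mu$ for all $u\in\cC$.
\item[(iv)] If $U$ is open and $b\in\cC(U)$, then $bZ\in\fg(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
These properties hold for $hX_f$, with $\dv(hX_f)=X_fh-h\cL f$. They are preserved by linear combinations, so we only have to consider brackets. Property (i) is clear, and in (ii) the second order terms cancel. For (iii), one has $\dv[Z,Z']=Z\dv Z'-Z'\dv Z$. For (iv), take $b'\in\cC(U)$ equal to $1$ near $\supp b$, and write
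$$b[Z,Z']=[bZ,b'Z']+(Z'b)Z .\qedhere$$
\end{proof}

\subsection{A bound on the rank}

The second part of the following lemma is Malliavin's criterion \cite{Ma} for the existence of a smooth density.

\begin{lemma}\label{lem:frame}
Suppose that $\rk(x_0)\ge n$. There are an open neighbourhood $U$ of $x_0$, a map $\Phi=(\Phi_1,\dots,\Phi_n)\in\cC^n$ and $D_1,\dots,D_n\in\fg$ such that
\begin{equation}\label{eq:dual}
D_i\Phi_j=\delta_{ij}\quad\text{on }U .
\end{equation}
For every $u\in\cC(U)$, the measure $\Phi_*(u\mu)$ has a density $\rho_u\in C_c^\infty(\R^n)$, and
\begin{equation}\label{eq:rho}
\partial_i\rho_u=\rho_{D_iu+u\dv D_i}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $Z_i\in\fg$ and $\Phi_j\in\cC$ such that the matrix $(Z_i\Phi_j)$ is invertible at $x_0$. By Proposition \ref{prop:test} (iii), the entries of its inverse coincide near $x_0$ with functions $c_{ik}\in\cC$. Set $D_i=\sum_kc_{ik}Z_k$.

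For $F\in C^\infty(\R^n)$ and $u\in\cC(U)$, apply Lemma \ref{lem:g} (iii) to $uF(\Phi)\in\cC$. This gives
$$\int(\partial_iF)(\Phi)\,u\,d\mu=-\int F(\Phi)\,(D_iu+u\dv D_i)\,d\mu .$$
Since $D_iu+u\dv D_i\in\cC(U)$, the identity can be iterated. All the distributional derivatives of the compactly supported measure $\Phi_*(u\mu)$ are thus finite measures, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:rank}
If \eqref{U} holds, then $\rk\le\nu$. The set $\Omega$ is open and dense.
\end{proposition}

\begin{proof}
Let $\rk(x_0)\ge n\ge1$, and use the notation of Lemma \ref{lem:frame}. Take $\chi\in\cC(U)$ with $\chi\ge0$ and $\chi(x_0)=1$. Set $a=\Phi(x_0)$ and $q=\chi|\Phi-a|^2\in\cC$. Since $\|P_tu-u\|_\infty\le t\|\cL u\|_\infty$ on $\cC$, we have
$$P_t\chi(x_0)\ge1-Ct,\qquad P_tq(x_0)\le Ct .$$
Let $\theta_r:\R^n\to[0,1]$ be continuous, equal to $1$ on $B(a,r)$ and to $0$ outside $B(a,2r)$. Then $\chi\le\chi\,\theta_r(\Phi)+r^{-2}q$. Since $\rho_\chi$ is bounded, $\|\chi\,\theta_r(\Phi)\|_1\le Cr^n$. Applying $P_t$ at $x_0$ and using \eqref{U}, we obtain
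$$1-Ct\le Ct^{-\nu/2}r^n+Ctr^{-2}.$$
Take $r=2\sqrt{Ct}$ and let $t\to0$. It follows that $n\le\nu$.

By \eqref{eq:dual}, $\rk\ge n$ on $U$. So $\rk$ is lower semicontinuous, bounded and integer-valued. Any non-empty open set contains a point where $\rk$ attains its maximum over that set, and such a point belongs to $\Omega$.
\end{proof}

\section{Integration of vector fields via vanishing viscosity}\label{sec:flows}

Fix $x_0\in\Omega$ and set $n=\rk(x_0)$. Let $U$, $\Phi$ and $D_i$ be as in Lemma \ref{lem:frame}, with $U$ so small that $\rk=n$ on $U$. If $n=0$, the sums below are empty and $\R^n$ is a point.

At every $x\in U$, the $D_i$ define a basis of $T_x$. Therefore
\begin{equation}\label{eq:basis}
Zu=\sum_i(Z\Phi_i)\,D_iu\quad\text{on }U,\qquad Z\in\fg,\ u\in\cC .
\end{equation}
In particular, $[D_i,D_j]=0$ on $U$. Set $a_{ij}=\Upsilon(\Phi_i,\Phi_j)$. Applying \eqref{eq:basis} twice gives $\Upsilon(u,v)=\sum_{i,j}a_{ij}D_iuD_jv$ on $U$. After an integration by parts,
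\begin{equation}\label{eq:L}
\cL u=-\sum_{i,j}(D_i+\dv D_i)(a_{ij}D_ju),\qquad u\in\cC(U).
\end{equation}
Consider the Lie algebra
$$\fV:=\Big\{\sum_ib_iD_i\ ;\ b_i\in\cC(U)\Big\}.$$
By \eqref{eq:basis} and Lemma \ref{lem:g} (iv), we have $\fV=\fg(U)$.

\begin{definition}
A field $Z\in\fV$ is \emph{integrable} if, for every $g\in\cC(U)$, there are a compact set $K\subset U$ and a $C^1$ curve $u:\R\to\cC_K$ such that $u'=Zu$ and $u(0)=g$.
\end{definition}

The purpose of this section is to prove the following.

\begin{theorem}\label{thm:flow}
Every $Z\in\fV$ is integrable.
\end{theorem}

Since $\fV=\fg(U)$, this is the combination of Propositions \ref{prop:visc} and \ref{prop:lie} below.

\subsection{Energy estimates}

For $u,v\in\cC(U)$ and an integer $k\ge0$, set
$$\langle u,v\rangle_k:=\sum_{|\gamma|\le k}\langle D^\gamma u,D^\gamma v\rangle,\quad |u|_k^2:=\langle u,u\rangle_k,\quad \cE_k(u):=\sum_{|\gamma|\le k}\cE(D^\gamma u,D^\gamma u).$$
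By \eqref{eq:L},
\begin{equation}\label{eq:norms}
\|u\|_{H^{2k}}\le C_k|u|_{2k}.
\end{equation}
Conversely, Lemma \ref{lem:g} (i) gives $|u|_k\lesssim\|u\|_{H^{m}}$ for some $m=m(k)$, on which we need no information. So the norms $|\cdot|_k$ define the topology of $\cC_K$ for every compact $K\subset U$. In particular, $\cC_K$ is complete for this family of norms.

\begin{lemma}\label{lem:energy}
Let $u,v\in\cC(U)$ and $k\ge0$.
\begin{itemize}
\item[(i)] For $Z=\sum_ib_iD_i\in\fV$, one has $|\langle Zu,u\rangle_k|\le C_k|u|_k^2$. The constant is uniform when the $b_i$ stay in a bounded subset of $H^\infty$.
\item[(ii)] $\langle\cL u,u\rangle_k\ge\cE_k(u)-C_k|u|_k^2$.
\item[(iii)] For $Z=hX_f$, with $h\in\cC(U)$ and $f\in\cC$, one has
$$|\langle Zv,u\rangle_k|\le C_k|v|_k\big(|u|_k+\cE_k(u)^{1/2}\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
We claim that, for $c\in\cC$,
\begin{equation}\label{eq:odd}
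\Big|\int c\,D^\beta u\,D^\gamma u\,d\mu\Big|\le C|u|_k^2\qquad\text{if }m:=|\beta|+|\gamma|\le2k+1 .
\end{equation}
Here $C$ is controlled by the uniform norms of finitely many derivatives of $c$. We argue by induction on $m$. Moving one derivative $D_i$ from one factor to the other changes the sign of the integral, up to an integral of the same type and of order $m-1$. If $m\le2k$, such moves lead to an integral in which both factors have order at most $k$. If $m=2k+1$, then $m$ moves exchange $\beta$ and $\gamma$, because the $D_i$ commute. As $m$ is odd, the integral equals its opposite up to terms of order $2k$. This proves \eqref{eq:odd}.

Statement (i) follows at once. For (ii), write
$$\langle D^\gamma\cL u,D^\gamma u\rangle=\cE(D^\gamma u,D^\gamma u)+\langle[D^\gamma,\cL]u,D^\gamma u\rangle .$$
By \eqref{eq:L}, the commutator has order at most $|\gamma|+1$, so \eqref{eq:odd} applies.

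For (iii), note that $[D^\gamma,Z]$ has order at most $|\gamma|$, and that
$$\langle ZD^\gamma v,D^\gamma u\rangle=-\langle D^\gamma v,(Z+\dv Z)D^\gamma u\rangle .$$
We conclude with the inequality $|Zw|^2\le h^2\,\Upsilon(f,f)\,\Upsilon(w,w)$, applied to $w=D^\gamma u$.
\end{proof}

Let $Z=\sum_ib_iD_i\in\fV$, and let $u:[0,T]\to\cC_K$ be continuous and piecewise $C^1$. By (i) and Gronwall's lemma,
\begin{equation}\label{eq:gronwall}
|u(t)|_k\le e^{C_kt}\Big(|u(0)|_k+\int_0^t|u'(s)-Zu(s)|_k\,ds\Big).
\end{equation}
Solutions of $u'=Zu$ are therefore unique. They are independent of $t$ outside $\supp Z:=\bigcup_i\supp b_i$.

If $Z$ is integrable, we write $u(t)=e^{tZ}g$. This defines a group of linear operators which commute with $Z$, preserve $\cC_K$ whenever $\supp Z\subset K\subset U$, and satisfy
\begin{equation}\label{eq:group}
|e^{tZ}g|_k\le e^{C_k|t|}|g|_k .
\end{equation}

\begin{lemma}\label{lem:homeo}
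If $Z$ is integrable, there are homeomorphisms $\varphi_t$ of $U$ such that $e^{tZ}g=g\circ\varphi_t$ for all $g\in\cC(U)$. The orbits $t\mapsto\varphi_t(y)$ are continuous.
\end{lemma}

\begin{proof}
By the Leibniz rule and uniqueness, $e^{tZ}$ is multiplicative. Hence $\|(e^{tZ}g)^m\|_2\le e^{C_0|t|}\|g^m\|_2$ for all $m\geq 1$. Taking $m$-th roots and letting $m\to+\infty$ gives $\|e^{tZ}g\|_\infty\le\|g\|_\infty$. By the Stone--Weierstrass theorem, $\cC(U)$ is dense in $C_0(U)$. So $(e^{tZ})$ extends to a strongly continuous group of automorphisms of $C_0(U)$, and the lemma follows from Gelfand duality.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $Z\in\fV$. Suppose that for every $g\in\cC(U)$ there are a compact set $K\subset U$ and continuous, piecewise $C^1$ curves $u_m:[0,1]\to\cC_K$ with $u_m(0)=g$ and
$$\lim_{m\to+\infty}\int_0^1|u_m'-Zu_m|_k\,dt=0\qquad\text{for every }k .$$
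Suppose that the same holds for $-Z$. Then $Z$ is integrable.
\end{lemma}

\begin{proof}
By \eqref{eq:gronwall}, $(u_m)$ is a Cauchy sequence in $C([0,1];\cC_K)$. Its limit satisfies $u(t)=g+\int_0^tZu(s)\,ds$, and it is supported in $\supp g\cup\supp Z$. We repeat the construction on successive unit intervals, in both directions.
\end{proof}

\subsection{Horizontal fields}

\begin{proposition}\label{prop:visc}
If $h\in\cC(U)$ and $f\in\cC$, then $Z=hX_f$ is integrable.
\end{proposition}

\begin{proof}
Let $g\in\cC(U)$ and $K=\supp g\cup\supp h$. Take $\chi\in\cC(U)$ equal to $1$ near $K$. Set $K'=\supp\chi$ and $R_t=[\cL,\chi]P_t$. By Lemma \ref{lem:off}, $R_t$ maps $\cC_K$ into $\cC_{K'}$, and
\begin{equation}\label{eq:R}
|R_tv|_k\le C_k\|v\|_2,\qquad v\in\cC_K,\ 0<t\le1 .
\end{equation}
Throughout the proof, $t\in[0,1]$ and $k\ge1$.

\smallskip
\emph{Step 1: a viscous equation.} Fix $\eps\in(0,1]$ and define
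$$v_0(t)=\chi P_{\eps t}g,\qquad v_{j+1}(t)=\int_0^t\chi P_{\eps(t-s)}Zv_j(s)\,ds .$$
These are $C^1$ curves in $\cC_{K'}$, because $P_t$ acts smoothly on $H^\infty$ and multiplication by $\chi$ is continuous there. Since $Zv_j$ is supported in $K$, we have
$$(\partial_t+\eps\cL)v_0=\eps R_{\eps t}g,\qquad(\partial_t+\eps\cL)v_{j+1}=Zv_j+\eps r_j,$$
where $r_j(t)=\int_0^tR_{\eps(t-s)}Zv_j(s)\,ds$.

Set $m_j(t)=\sup_{s\le t}|v_j(s)|_k^2$. By \eqref{eq:R}, $|r_j(t)|_k^2\lesssim m_j(t)$. Lemma \ref{lem:energy} (ii) and (iii) give
\begin{align*}
\frac12\frac d{dt}|v_{j+1}|_k^2&\le-\eps\,\cE_k(v_{j+1})+C|v_{j+1}|_k^2+Cm_j^{1/2}\big(|v_{j+1}|_k+\cE_k(v_{j+1})^{1/2}\big)\\
&\le C_{k,\eps}\big(|v_{j+1}|_k^2+m_j\big).
\end{align*}
As $v_{j+1}(0)=0$, we obtain $m_{j+1}(t)\le C'_{k,\eps}\int_0^tm_j(s)\,ds$. Hence $m_j(1)\le(C'_{k,\eps})^j\,m_0(1)/j!$.

The series $u_\eps=\sum_jv_j$ therefore converges in $C([0,1];\cC_{K'})$. By the equations above, so does the series of its derivatives. We have $u_\eps(0)=g$ and
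\begin{equation}\label{eq:visc}
u_\eps'-Zu_\eps=\eps(r-\cL u_\eps),\qquad r(t)=R_{\eps t}g+\int_0^tR_{\eps(t-s)}Zu_\eps(s)\,ds .
\end{equation}

\smallskip
\emph{Step 2: uniform bounds.} The constants are now independent of $\eps$. By \eqref{eq:R}, $|r(t)|_k\le C_k\sup_{s\le t}|u_\eps(s)|_1$. We pair \eqref{eq:visc} with $u_\eps$, and this time we use Lemma \ref{lem:energy} (i) and (ii). Since $\cE_k\ge0$,
$$\frac d{dt}|u_\eps(t)|_k^2\le C_k\sup_{s\le t}|u_\eps(s)|_k^2 .$$
Thus $|u_\eps(t)|_k\le C_k|g|_k$ for every $k\ge1$. Going back to \eqref{eq:visc}, we find
$$|u_\eps'-Zu_\eps|_k\le C_k\,\eps\,|g|_{k+2}.$$
The field $-Z$ has the same form as $Z$, so Lemma \ref{lem:approx} applies.
\end{proof}

\subsection{Sums and brackets}

\begin{proposition}\label{prop:lie}
The integrable fields form a Lie subalgebra of $\fV$.
\end{proposition}

\begin{proof}
Real multiples of integrable fields are integrable. Let $Z=\sum_ib_iD_i$ and $Y=\sum_ic_iD_i$ be integrable, and let $g\in\cC(U)$.

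\smallskip
\emph{Step 1: sums.} We use Trotter's formula. For $\tau=1/m$, $0\le j<m$ and $0\le s\le\tau$, set
$$w=e^{sY}(e^{\tau Z}e^{\tau Y})^jg,\qquad u_m(j\tau+s)=e^{sZ}w .$$
These functions are supported in a fixed compact subset of $U$. By \eqref{eq:group}, $|w|_k\le C_k|g|_k$ uniformly in $m$, $j$ and $s$. Moreover,
$$u_m'-(Z+Y)u_m=(e^{sZ}-I)Yw-Y(e^{sZ}-I)w .$$
Since $|(e^{sZ}-I)v|_k\le C_ks|v|_{k+1}$, the right-hand side is $O(\tau)$ in every norm $|\cdot|_k$. By Lemma \ref{lem:approx}, $Z+Y$ is integrable.

\smallskip
\emph{Step 2: limits.} Let $W_m$ be integrable fields whose coefficients converge to those of $W$ in some $\cC_K$ with $K\subset U$. By the uniformity in Lemma \ref{lem:energy} (i), the curves $u_m(t)=e^{tW_m}g$ are bounded in every norm $|\cdot|_k$, uniformly in $m$ and $|t|\le1$. Hence $u_m'-Wu_m=(W_m-W)u_m$ tends to $0$, and $W$ is integrable.

\smallskip
\emph{Step 3: conjugation.} We claim that $Y_t:=e^{tZ}Ye^{-tZ}$ belongs to $\fV$, as an operator on $\cC(U)$. Set $G_i(t)=e^{tZ}D_ie^{-tZ}$. We have $[Z,D_i]=-\sum_j(D_ib_j)D_j$, and $e^{tZ}$ is multiplicative. So, for $u\in\cC(U)$,
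$$\frac d{dt}G_i(t)u=-\sum_j\big(e^{tZ}D_ib_j\big)\,G_j(t)u .$$
At a fixed point $x\in U$, this is a linear differential system whose coefficients do not depend on $u$. The linear form $u\mapsto G_i(t)u(x)$ is thus a linear combination of the forms $u\mapsto D_ju(x)$. The same is then true for $Y_t=\sum_i(e^{tZ}c_i)\,G_i(t)$.

All the functions $Y_tu$ are supported in $K=\supp Z\cup\supp Y$. Take $\chi\in\cC(U)$ equal to $1$ near $K$. Testing on $\chi\Phi_j$ identifies the coefficients:
$$Y_t=\sum_jY_t(\chi\Phi_j)\,D_j .$$
This proves the claim. The field $Y_t$ is integrable, its group being $s\mapsto e^{tZ}e^{sY}e^{-tZ}$.

\smallskip
\emph{Step 4: brackets.} The curve $t\mapsto Y_t(\chi\Phi_j)$ is differentiable in $\cC_K$, with derivative $[Z,Y](\chi\Phi_j)$ at $t=0$. So the coefficients of $(Y_t-Y)/t$ converge in $\cC_K$ to those of $[Z,Y]$. By the first three steps, $[Z,Y]$ is integrable.
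\end{proof}

\section{Construction of charts via a contracting flow}\label{sec:charts}

We keep the notation of Section \ref{sec:flows}.

\begin{proposition}\label{prop:inj}
The map $\Phi$ is injective on a neighbourhood of $x_0$.
\end{proposition}

\begin{proof}
Take $\chi\in\cC(U)$ equal to $1$ on an open neighbourhood $W$ of $x_0$, and $\eta\in\cC(W)$ equal to $1$ near $x_0$. Let $V$ be an open neighbourhood of $x_0$ on which $\eta=1$, so small that
\begin{equation}\label{eq:small}
\diam\Phi(V)\cdot\sum_i\|D_i\eta\|_\infty\le\tfrac12 .
\end{equation}
Take $\psi\in\cC(V)$ equal to $1$ near $x_0$, and an even integer $k>\nu/2+1$. By \eqref{eq:norms} and Lemma \ref{lem:compact}, the set
$$\mathcal K:=\{v\in\cC_{\supp\psi}\ ;\ |v|_k\le|\psi|_k+1\}$$
is equicontinuous. So there is an open neighbourhood $V'\subset\{\psi=1\}$ of $x_0$ such that
\begin{equation}\label{eq:equi}
|v(y)-v(y')|\le\tfrac12,\qquad v\in\mathcal K,\ y,y'\in V' .
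\end{equation}
We shall prove that $\Phi$ is injective on $V'$. Fix $z\in\Phi(V')$ and consider
$$Z=-\chi\sum_i(\Phi_i-z_i)D_i\in\fV .$$
By Theorem \ref{thm:flow} and Lemma \ref{lem:homeo}, this field has a flow $\varphi_t$.

\smallskip
\emph{Step 1: forward orbits starting in $V$ stay in $W$.} Let $y\in V$ and $y_t=\varphi_t(y)$. For $u\in\cC(U)$ we have $\frac d{dt}u(y_t)=Zu(y_t)$. As long as the orbit remains in $W$, the choice $u=\chi\Phi_j$ gives
$$\Phi(y_t)-z=e^{-t}(\Phi(y)-z).$$
By \eqref{eq:small} we then have $|\frac d{dt}\eta(y_t)|\le\frac12e^{-t}$, hence $\eta(y_t)\ge\frac12$. Since $\{\eta\ge\frac12\}$ is a compact subset of $W$, the orbit remains in $W$ for all $t\ge0$. If moreover $\Phi(y)=z$, then $Zu(y_t)=0$ for all $u$, so that $y_t=y$.

\smallskip
\emph{Step 2: the flow flattens functions on $V$.} Let $u\in\cC(U)$, $y\in V$ and $t\ge0$. For $0\le s\le t$, set
$$G(s)=\big(D_ie^{(t-s)Z}u\big)(y_s).$$
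Since $[Z,D_i]=D_i$ on $W$, we have $G'=G$. Thus $D_ie^{tZ}u=e^{-t}e^{tZ}D_iu$ on the open set $V$. By iteration,
$$D^\gamma e^{tZ}u=e^{-|\gamma|t}\,(D^\gamma u)\circ\varphi_t\quad\text{on }V .$$
All the derivatives of $e^{tZ}u$ of positive order therefore tend to $0$ uniformly on $V$. By the Leibniz rule,
\begin{equation}\label{eq:flat}
\limsup_{t\to+\infty}|\psi\,e^{tZ}u|_k\le\|u\|_\infty|\psi|_k .
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Suppose that $y\neq y'$ are two points of $V'$ with $\Phi(y)=\Phi(y')=z$. Choose $u\in\cC(U)$ with $0\le u\le1$, $u(y)=1$ and $u(y')=0$. By \eqref{eq:flat}, the function $v=\psi\,e^{tZ}u$ belongs to $\mathcal K$ for large $t$. But $y$ and $y'$ are fixed by the flow, so $v(y)=1$ and $v(y')=0$. This contradicts \eqref{eq:equi}.
\end{proof}

\begin{proposition}\label{prop:chart}
There is an open neighbourhood $O\subset U$ of $x_0$ such that $\Phi$ is a homeomorphism from $O$ onto an open ball $B\subset\R^n$. The measure $\Phi_*(\mu|_O)$ has a smooth positive density, and $\cC(O)=C_c^\infty(B)\circ\Phi|_O$.
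\end{proposition}

\begin{proof}
Let $V'$ be as above. Take a new function $\chi\in\cC(V')$, with $\chi\ge0$ and $\chi=1$ on an open neighbourhood $W'$ of $x_0$. By injectivity, the compact set $\Phi(\supp\chi\setminus W')$ does not contain $\Phi(x_0)$. Let $B$ be an open ball centred at $\Phi(x_0)$ and disjoint from this set. Then
$$O:=W'\cap\Phi^{-1}(B)=\supp\chi\cap\Phi^{-1}(B)$$
is an open neighbourhood of $x_0$.

On $B$, the smooth function $\rho=\rho_\chi$ is the density of $\Phi_*(\mu|_O)$. By \eqref{eq:rho}, $\partial_i\rho$ is the density of $\Phi_*((\dv D_i)\,\mu|_O)$ there, so that
$$|\partial_i\rho|\le\|\dv D_i\|_\infty\,\rho\quad\text{on }B .$$
Since $\mu(O)>0$, Gronwall's lemma along segments shows that $\rho>0$ everywhere on $B$. Hence $B\subset\Phi(\supp\chi)$, that is, $\Phi(O)=B$. Being continuous and injective on the compact set $\supp\chi$, the map $\Phi$ restricts to a homeomorphism from $O$ onto $B$.

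If $u\in\cC$, then $u\circ(\Phi|_O)^{-1}=\rho_{\chi u}/\rho$ almost everywhere on $B$. By continuity this holds everywhere, so the function is smooth. Conversely, if $F\in C_c^\infty(B)$, the extension by zero of $F\circ\Phi|_O$ is $\chi F(\Phi)$. It belongs to $\cC(O)$ by Proposition \ref{prop:test}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(b)} and {\rm(c)}]
Proposition \ref{prop:chart} provides a chart around each point of $\Omega$. Its components belong to $\cC$, and every element of $\cC$ is smooth in every such chart. The transition maps are therefore smooth. A partition of unity gives $C_c^\infty(\Omega)=\cC(\Omega)$.

In a chart, the chain rule gives $D_i=\partial_i$, hence $\dv D_i=\partial_i\rho/\rho$. So \eqref{eq:L} is \eqref{eq:H}. The matrix $(a_{ij})$ is non-negative because $\Upsilon$ is. The combinations with smooth coefficients of the fields $\sum_ja_{ij}\partial_j$ and of their iterated brackets form a Lie algebra. It contains the restrictions to the chart of all the fields $hX_f$, hence those of $D_1,\dots,D_n$. This is the bracket condition, and (b) is proven.

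Suppose now that $\cL$ is a H\"ormander operator on some open set $O$. Then $C_c^\infty(O)\subset\cC$, and the elements of $\cC$ are smooth on $O$ by \eqref{eq:hypo}. In local coordinates, $X_f=\sum_{i,j}a_{ij}(\partial_if)\partial_j$. By the bracket condition, $T_x$ is the tangent space of $O$ at $x$. So $\rk$ is locally constant on $O$, which proves (c).
\end{proof}

\section{Consequences for Sobolev algebras}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
If (ii) holds, then $\Omega=M$, and Theorem \ref{thm:main} (b) gives (i). If (i) holds, then $H^\infty=C^\infty(M)$ by \eqref{eq:hypo}, so $A(\infty,2)$ holds. By Proposition \ref{prop:test} (i), $L^p_\infty=H^\infty$. The rank is locally constant by Theorem \ref{thm:main} (c).

Finally, under $A(\infty,p)$, the rank is invariant under homeomorphisms preserving $\mu$ and $\cE$. So $M\setminus\Omega$ is a closed invariant set different from $M$. If all orbits are dense, it is empty.
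\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fail}]
By Theorem \ref{thm:main}, $L^p_\infty$ is not an algebra. By polarisation, there is $f\in L^p_\infty$ with $f^2\notin L^p_\infty$, hence $f^2\notin L^p_{\alpha_0}$ for some $\alpha_0$. Under \eqref{U}, this function $f$ is bounded.
\end{proof}

\begin{proposition}\label{prop:ell}
Let $\cL=-\dv(A\nabla)$ on $\R^N$, with $A$ real, symmetric, bounded, measurable and uniformly elliptic. Assume that $A(\alpha,p)$ holds for some $p\in(1,+\infty)$ and arbitrarily large $\alpha$. Then there is an open set of full measure with a smooth structure in which $\cL$ has the form \eqref{eq:H}, with $(a_{ij})$ positive definite.
\end{proposition}

\begin{proof}
By Nash's theorem \cite{Na}, the semigroup is Feller and satisfies $(U_N)$. Thus Theorem \ref{thm:main} applies, and $\rk\le N$. Let $\Omega'$ be the open set of points where $\det\big(\Upsilon(f_i,f_j)\big)\ne0$ for some $f_1,\dots,f_N\in\cC$. On $\Omega'$ the rank equals $N$. So $\Omega'\subset\Omega$, and $(a_{ij})$ is invertible there.

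Take a countable subset of $H^\infty$ which is dense in $\cF=W^{1,2}(\R^N)$. The gradients of its elements span $\R^N$ at almost every point. On any given compact set, these functions coincide with elements of $\cC$. Since $\Upsilon(f,g)=A\nabla f\cdot\nabla g$ almost everywhere, $\Omega'$ has full measure.
\end{proof}

\begin{rem}
On a compact diffusion space, our hypothesis can be read on the eigenfunctions. Property $A(\infty,2)$ holds if and only if $\cL$ has an orthonormal eigenbasis $(e_i)_{i\ge1}$, with eigenvalues satisfying $1+\lambda_i\gtrsim i^\delta$ for some $\delta>0$, such that
$$\|e_ie_j\|_{H^k}\le C_k(1+\lambda_i+\lambda_j)^{C_k}\qquad\text{for all }i,j,k .$$
Necessity follows from the continuity of the product and from the bound $\operatorname{Tr}P_t\lesssim t^{-\nu/2}$. Sufficiency holds because the elements of $H^\infty$ then have rapidly decreasing coefficients. Polynomial bounds on products of eigenfunctions are thus enough to force a smooth structure on a dense open set.
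\end{rem}

\appendix

\section{About the size of the singular set}\label{app}

\begin{proposition}
Let $S$ be a non-empty closed nowhere dense subset of $\T$. There is a compact diffusion space satisfying $A(\infty,p)$ for all $p\in(1,+\infty)$ whose singular set is homeomorphic to $S$ and has measure $2\pi|S|$.
\end{proposition}

\begin{proof}
Choose $w\in C^\infty(\T)$ with $0\le w\le1$ and $w^{-1}(0)=S$. Since $w\geq 0$, we have $|w'|^2\lesssim w$. Let $M$ be the quotient of $\T^2\ni(x,\theta)$ in which each circle $\{x\}\times\T$ with $x\in S$ is collapsed to a point. Let $\mu$ be the image of the Lebesgue measure, and set $O=\{w>0\}\times\T$. Define $\cE$ as the closure of
$$\int_{\T^2}|\partial_xu|^2\,dx\,d\theta+\int_Ow^{-2}|\partial_\theta u|^2\,dx\,d\theta,\qquad u\in C^\infty(\T)+C_c^\infty(O),$$
where the elements of $C^\infty(\T)$ are viewed as functions of $x$. This is a strongly local regular Dirichlet form, and $\cL=-\partial_x^2-w^{-2}\partial_\theta^2$ on $O$.

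Let $\cN$ be the space of smooth functions on $O$, extended by zero, which are $O(w^N)$ for every $N$ together with all their derivatives. We claim that
\begin{equation}\label{eq:ex}
H^\infty=C^\infty(\T)+\cN .
\end{equation}
Using cut-offs of the form $\eta(w/\delta)$, one sees that $\cN$ lies in the domain of $\cL$. The right-hand side of \eqref{eq:ex} is stable under $\cL$, so it is contained in $H^\infty$.

Conversely, let $u\in H^\infty$. Averaging in $\theta$ commutes with $\cL$, and $\cL$ acts on functions of $x$ as the Laplacian of $\T$. We may thus assume that $u$ has zero mean in $\theta$, and in particular that it vanishes almost everywhere outside $O$. Every $v\in\cF$ with zero mean in $\theta$ satisfies $\|v/w\|_2^2\le\cE(v,v)$. Set $\phi=(w+\delta)^{-N}$, so that $|\phi'|^2\le C_N\phi^2/w$. Then
\begin{align*}
\|\phi u/w\|_2^2&\le\cE(\phi u,\phi u)=\langle\cL u,\phi^2u\rangle+\|\phi'u\|_2^2\\
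&\le\|\phi\cL u\|_2\|\phi u\|_2+C_N\|\phi u/w\|_2\|\phi u\|_2 .
\end{align*}
Letting $\delta\to0$, we get $\|w^{-N-1}u\|_2\lesssim\|w^{-N}u\|_2+\|w^{-N}\cL u\|_2$. By induction on $N$, $w^{-N}\cL^ku\in L^2$ for all $N$ and $k$.

On the cylinder $|x-x_0|<c\,w(x_0)$, use the variables $(x-x_0)/w(x_0)$ and $\theta$. In these variables $w(x_0)^2\cL$ is uniformly elliptic, with coefficients that are smooth uniformly in $x_0$. Interior elliptic estimates now give $u\in\cN$, and \eqref{eq:ex} follows.

So $H^\infty$ is a dense subalgebra of $C(M)$, stable under $P_t$ and $\cL$. The semigroup is therefore Feller, and $A(\infty,p)$ holds for all $p$ by Proposition \ref{prop:test} (i). The elements of $\fg$ preserve the ideal $\cN$, and modulo $\cN$ they act as smooth multiples of $\partial_x$. The rank is thus $1$ at the collapsed points and $2$ on $O$. Since $S$ has empty interior, the singular set is exactly the set of collapsed points.
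\end{proof}

\end{document}
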